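\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, amscd}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Cont}{Cont}

\begin{document}

\title[Spaces of contact structures as spaces of dividing sets]{Spaces of Tight Contact Structures as Spaces of Dividing Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sutured TQFT attaches an algebraic invariant to each dividing set on a surface $\Sigma$, and so to each path component of the space of tight contact structures on $S^1\times\Sigma$. We determine that space itself: it is weakly homotopy equivalent to the space of dividing sets. We prove the analogous statement for universally tight structures on sutured Seifert manifolds. On a closed Seifert manifold with hyperbolic base, we show that every universally tight circle-invariant structure with non-empty dividing set lies in a weakly contractible component of the space of contact structures. This determines the contact mapping class groups of these manifolds, and the weak homotopy types of their contactomorphism groups. We give an application to spaces of Legendrian knots.
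\end{abstract}

\maketitle

\section{Introduction}

This paper compares two spaces. The points of one are contact structures on a 3-manifold with a circle action. The points of the other are multicurves on the quotient surface.

A contact structure invariant under the action has a \emph{dividing set}, which consists of the orbits tangent to the contact planes. Lutz \cite{Lutz} showed that the dividing set determines the structure up to equivariant isotopy. Giroux \cite{Gi01} and Honda \cite{HondaII} then showed that symmetry loses nothing at the level of isotopy classes: the tight contact structures on $S^1\times\Sigma$ with vertical sutures correspond bijectively to the dividing sets on $\Sigma$ without contractible closed curves. This bijection underlies the sutured TQFT of Honda, Kazez and Mati\'c \cite{HKM}. Fink \cite{Fink} identified that theory, over $\Z_2$, with a construction using exterior algebras.

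All of these results concern path components. Much less is known about the topology of the components, or equivalently about contactomorphism groups. Eliashberg and Mishachev \cite{EM} proved that the tight structures on a ball form a contractible space. Contact mapping class groups were computed for $S^1\times S^2$ by Ding and Geiges \cite{DG}, for Legendrian circle bundles by Giroux and Massot \cite{GM}, and for standard lens spaces by Min \cite{Min}. The work closest to ours is that of Fern\'andez, Mart\'inez-Aguinaga and Presas \cite{FMP} and of Fern\'andez and Min \cite{FM}. They find full homotopy types in a number of cases, including Legendrian circle bundles over surfaces with boundary and complements of certain Seifert fibered links.

Those arguments cut along convex surfaces whose dividing sets are rigid. For the structures of sutured TQFT this rigidity is not available: the dividing set of a vertical annulus or torus changes under isotopy, and has arbitrarily many components. We are not aware of an earlier computation of the contact mapping class group for any of the closed contact manifolds treated below.

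\subsection{Summary of the setting}

We describe the objects informally here, and precisely in Section \ref{sec:not}.

Let $\pi:M\to\Sigma$ be the Seifert fibration given by a circle action. A dividing set on $\Sigma$ is \emph{essential} if none of its closed curves bounds a disk with at most one cone point. With suitable boundary conditions, there are three spaces:
\begin{itemize}
\item the space $\cC$ of universally tight contact structures on $M$;
\item the subspace $\cI$ of invariant ones;
\item the space $\cD$ of essential dividing sets on $\Sigma$.
\end{itemize}
The relation between $\cI$ and $\cD$ is elementary, and the components of $\cD$ are weakly contractible. The problem is to decide whether an arbitrary family of contact structures can be made invariant.

\subsection{Main Results}

The following are stated more precisely as Theorems \ref{thm:bounded} and \ref{thm:closed}.

\begin{theorem}
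Suppose that $\Sigma$ has boundary, and that $\partial M$ is convex with vertical sutures. Then $\cI\to\cC$ is a weak homotopy equivalence, and $\cC$ has the weak homotopy type of $\cD$. In particular, every component of the space of tight contact structures on $S^1\times\Sigma$ with vertical sutures is weakly contractible.
\end{theorem}

\begin{theorem}
Suppose that $\Sigma$ is a closed hyperbolic orbifold, and let $\xi$ be an invariant contact structure with non-empty essential dividing set. Then the component of $\xi$ in the space of all contact structures on $M$ is weakly contractible.
\end{theorem}

On a circle bundle over a surface of genus at least two, this covers every universally tight structure that cannot be made transverse to the fibers \cite{Gi01}. It includes the non-fillable examples of \cite{Massot}, whose Heegaard Floer invariants vanish.

We draw two consequences, Corollary \ref{cor:cont} and Theorem \ref{thm:leg}. The first is an analogue of the Smale conjecture.

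\begin{corollary}
For $(M,\xi)$ as in the last theorem, the inclusion $\Cont(M,\xi)\to\Diff(M)$ is a weak homotopy equivalence onto the union of the components that preserve the isotopy class of the dividing set. Thus a contactomorphism that is smoothly isotopic to the identity is contact isotopic to it, and the identity component of $\Cont(M,\xi)$ is weakly equivalent to the circle acting on $M$.
\end{corollary}

\begin{theorem}
If moreover $M$ is a circle bundle, the space of Legendrian knots isotopic to the fiber, with twisting number zero, is weakly equivalent to the dividing set itself.
\end{theorem}

The outline of the proof resembles Fink's proof that sutured TQFT is unique \cite[Section 4]{Fink}: we compare two theories on disks, and pass to other surfaces by cutting along arcs. Two further ideas are needed for families.

First, we cannot make one cutting surface convex throughout a family. We arrange instead that, at each parameter, one of several parallel copies is convex. This is a parametric form of Colin's discretization of isotopies \cite{Colin}. It is related to the use of parallel copies by Hatcher \cite{Hatcher} and to the microfibration argument of \cite{FMP}.

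Second, we make no attempt to control the dividing sets on these copies. Each one that occurs also occurs for invariant structures, and a Mayer--Vietoris comparison accounts for all of them at once.

\subsection{Further questions}

We do not treat virtually overtwisted structures on Seifert manifolds. For these, the solid torus argument of Section \ref{sec:disks} breaks down, because the dividing set of a meridian disk can change.

We also leave open the case of graph manifolds. The tori between Seifert pieces have convex representatives of many slopes, so Lemma \ref{lem:vertical} has no direct analogue for them.

Finally, Fink's contact element is an explicit function on $\pi_0\cD$. It would be interesting to have an equally explicit invariant of families for sutured manifolds where the space of tight structures has higher homotopy.

\subsection{Organization}

Section \ref{sec:not} sets notation and describes invariant structures. Section \ref{sec:cut} recalls the convex surface theory we use and explains how to cut in families. Section \ref{sec:disks} treats solid tori. Section \ref{sec:equiv} proves the two main theorems, and Section \ref{sec:app} gives the applications.

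\section{Seifert Manifolds, Dividing Sets, and Invariant Structures}
\label{sec:not}

Contact structures are positive and cooriented, and contactomorphisms preserve the coorientation. Spaces carry the $C^\infty$ topology. When objects are required to agree with a germ near a closed set, we take the direct limit over neighborhoods of that set. The members of a compact family then agree on a common neighborhood.

\subsection{Dividing sets}

Let $M$ be a compact, connected, oriented 3-manifold with an effective circle action that has no fixed points. Let $X$ generate the action, and let $\pi:M\to\Sigma$ be the quotient map. Then $\Sigma$ is an oriented orbifold, and we write $\Sigma^\circ$ for the complement of its cone points. We always assume that $\Sigma$ has boundary, or is closed and hyperbolic. The universal cover of $M$ is then $\widetilde\Sigma\times\R$, with $\widetilde\Sigma$ contractible.

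\begin{defi}
A \emph{dividing set} on $\Sigma$ is a non-empty, compact, properly embedded 1-manifold $K\subset\Sigma^\circ$ that meets every boundary circle, together with a sign on each component of $\Sigma\setminus K$, such that the sign changes across $K$. The points of $F=\partial K$ are the \emph{sutures}. We call $K$ \emph{essential} if none of its closed components bounds a disk containing at most one cone point.
\end{defi}

Let $\cD$ be the space of essential dividing sets with a fixed germ along $\partial\Sigma$. Its components are weakly contractible, by the classical results on spaces of arcs and essential curves in surfaces \cite{Gramain}, applied in $\Sigma^\circ$.

\subsection{Invariant contact structures}

An invariant contact structure $\xi$ has an invariant contact form $\alpha$. Put $u=\alpha(X)$, a function on $\Sigma$. Since $d\alpha(X,\cdot)=-du$, zero is a regular value of $u$. At a singular fiber the isotropy rotates the normal plane non-trivially, which forces $u\ne0$. We define
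$$K(\xi)=u^{-1}(0),$$
with the signs of $u$ on its complement.

If $M$ has boundary, a \emph{boundary condition} is an invariant contact germ $\zeta$ along $\partial M$ such that $K(\zeta)$ is transverse to $\partial\Sigma$ and meets each of its components.

\begin{defi}
The space $\cC=\cC(M,\zeta)$ consists of the universally tight contact structures on $M$ that equal $\zeta$ near $\partial M$. The subspace of invariant ones is $\cI=\cI(M,\zeta)$.
\end{defi}

By Gray's theorem, $\cC$ is a union of components of the space of all contact structures with this boundary condition. We need Lutz's theorem in the following form.

\begin{lemma}
\label{lem:lutz}
Let $Z$ be the union of $\partial\Sigma$ with finitely many disjoint arcs and closed curves in $\Sigma^\circ$. Let $\eta$ be an invariant contact germ along $\pi^{-1}(Z)$, with $K(\eta)$ transverse to $Z$. Consider the dividing sets that agree with $K(\eta)$ near $Z$ and meet every component of $\Sigma\setminus Z$. Over the space of these, the map $\xi\mapsto K(\xi)$, defined on invariant contact structures that extend $\eta$, is a fibration with weakly contractible fibers.
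\end{lemma}

\begin{proof}
Isotopies of $\Sigma$ lift to equivariant isotopies of $M$, so the map is a fibration. Fix $K$, and a connection form $\psi$ with curvature $\omega$. An invariant form is $u\psi+\beta$, with $u$ and $\beta$ defined on $\Sigma$, and the contact condition is
$$u^2\omega+u\,d\beta+\beta\wedge du>0.$$
The functions $u$ defining $K$ form a convex set. For each $u$, the solutions $\beta$ form a convex set, and the condition is open in $(u,\beta)$. So it suffices to find one solution for each $u$.

The form $\beta$ is given near $Z$. Extend it near $K$ so that $\beta\wedge du>0$ along $K$. Away from $K$, the condition reads $\omega+d\lambda>0$, where $\lambda=\beta/u$.

Let $R$ be a component of $\Sigma\setminus(Z\cup K)$, and let $R_\epsilon$ be the part of it where $|u|\ge\epsilon$. By hypothesis $R$ is adjacent to $K$. The integral of $\lambda$ over the part of $\partial R_\epsilon$ along $K$ is positive, of order $1/\epsilon$. Its integral over the part along $Z$ is $O(|\log\epsilon|)$. Hence
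$$\int_{R_\epsilon}\omega+\int_{\partial R_\epsilon}\lambda>0$$
for small $\epsilon$. This inequality is the only obstruction to extending $\lambda$ over $R_\epsilon$.
\end{proof}

An invariant structure lifts to an $\R$-invariant structure on $\widetilde\Sigma\times\R$. By Giroux's criterion \cite[Section 4]{Gi01}, the lift is tight exactly when the preimage of $K(\xi)$ has no closed component. That happens exactly when $K(\xi)$ is essential. So $\cI\to\cD$ is a weak equivalence, provided that in the closed case we discard the structures with $K(\xi)=\emptyset$.

Recall that a multicurve $\Delta$ \emph{divides} a singular foliation on a surface if, for some directing vector field and some area form, the divergence vanishes exactly on $\Delta$ and the field exits the region of positive divergence transversally. A surface is convex when its characteristic foliation is divided by some multicurve.

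\begin{lemma}
\label{lem:interlace}
Let $\xi$ be invariant, and let $a\subset\Sigma^\circ$ be transverse to $K(\xi)$. Suppose that $a$ is a closed curve meeting $K(\xi)$, or an arc with both ends on $K(\xi)$. Let $\delta\subset a$ contain exactly one point between any two consecutive points of $a\cap K(\xi)$. Then $\pi^{-1}(\delta)$ divides the characteristic foliation of $\pi^{-1}(a)$.
\end{lemma}

\begin{proof}
On $\pi^{-1}(a)$ we have $\alpha=u(s)\,d\theta+b(s)\,ds$, and the foliation is directed by $u\partial_s-b\partial_\theta$. Its divergence for the area form $h(s)\,ds\wedge d\theta$ has the sign of $(hu)'$. Choose $h>0$ so that the critical points of $hu$ are non-degenerate and are exactly the points of $\delta$. At a positive maximum and at a negative minimum of $hu$, the vector field exits the region where $(hu)'>0$.
\end{proof}

In particular, a boundary condition makes $\partial M$ convex, with vertical dividing curves.

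\begin{lemma}
\label{lem:germ}
The weak homotopy type of the pair $(\cC,\cI)$ depends only on the sutures and the signs of the arcs between them, and not on $\zeta$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:lutz}, two such germs $\zeta$ and $\zeta'$ are joined, in either order, by an invariant collar whose dividing set is a product. Attaching these collars gives maps between the two pairs.

Averaging gives an invariant contact vector field transverse to $\partial M$. By Lemma \ref{lem:lutz} and Gray's theorem, the union of the two collars is equivariantly isotopic, relative to its boundary, to a collar swept out by this field. Shrinking the latter collar shows that attaching it is homotopic to the identity.
\end{proof}

\subsection{Examples}

If $\Sigma$ is a disk without cone points, the components of $\cD$ are the chord diagrams studied in \cite[Section 5]{Fink}.

If $\Sigma$ is an annulus, a dividing set made of parallel spanning arcs gives the invariant neighborhood of a convex torus. One with many core circles gives a structure with Giroux torsion. Its contact element in \cite{Fink} is zero, because some region misses the boundary. Our results make no distinction between these two examples.

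\section{Cutting in Families}
\label{sec:cut}

\subsection{Convex surfaces}

Call a compact oriented surface $A\subset M$ \emph{admissible} if it is closed, or if it is properly embedded with Legendrian boundary and satisfies two conditions. Near $\partial A$, the singular points and closed leaves of the characteristic foliation of $\zeta$ must be non-degenerate. Also, no leaf in $\partial A$ may run from a negative singular point to a positive one.

Let $\cM(A)$ be the space of multicurves in $A$ with alternating signs on the complementary regions. Near $\partial A$ we fix these once and for all, compatibly with $\zeta$.

We collect the known results that we use. For (1)--(3), see \cite{Gi91}, \cite[Section 1]{CGH} and \cite[Section 2]{GM}. Item (4) is due to Eliashberg and Mishachev \cite{EM}; see also \cite{FMP} for this formulation. Items (5) and (6) are in \cite[Section 4]{Gi01}, and (5) is also in \cite{HondaII}.

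\begin{theorem}
\label{thm:known}
Let $A$ be admissible.
\begin{enumerate}
\item A $C^\infty$-small perturbation, supported away from $\partial A$, makes $A$ convex. The condition that $\Delta$ divides the characteristic foliation of $\xi$ on $A$ is open in $(\xi,\Delta)$.

\item The multicurves dividing a given characteristic foliation form a contractible space. If the contact structure is tight and $A$ is not a sphere, they have no contractible closed components.

\item Let $\eta$ be a contact germ along $\partial M\cup A$ that extends $\zeta$, and whose characteristic foliation on $A$ is divided by $\Delta$. Then the space of contact structures extending $\eta$ includes, by a weak equivalence, into the space of those that extend $\zeta$ and whose characteristic foliation on $A$ is divided by $\Delta$.

\item The tight contact structures on a ball, with a fixed germ along a convex boundary with connected dividing set, form a weakly contractible space.

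\item Suppose that $\Sigma$ has boundary and no cone points. Every tight structure on $S^1\times\Sigma$ extending $\zeta$ is isotopic to an invariant one with essential dividing set. Non-isotopic essential dividing sets give non-isotopic structures, all isotopies being relative to the boundary.

\item In an $\R$-invariant neighborhood of a convex torus with essential dividing curves, consider a Legendrian curve isotopic to an essential curve on the torus of a different slope. Its twisting relative to the torus framing is negative.
\end{enumerate}
\end{theorem}

Fix a union $\cC_0$ of components of $\cC$, and put $\cI_0=\cI\cap\cC_0$. Let $U(A)\subset\cC_0$ be the open set on which $A$ is convex. Let $\widetilde U(A)$ be the space of pairs $(\xi,\Delta)$, where $\xi\in\cC_0$ and $\Delta\in\cM(A)$ divides the characteristic foliation of $\xi$. For a germ $\eta$ along $\partial M\cup A$, let $\cC_0(\eta)$ be the space of members of $\cC_0$ that extend it, and define $\cI_0(\eta)$ likewise.

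\begin{lemma}
\label{lem:bundle}
The projection $\widetilde U(A)\to U(A)$ is a weak equivalence. The projection $\widetilde U(A)\to\cM(A)$ is a fibration, and $\cC_0(\eta)$ includes by a weak equivalence into its fiber over $\Delta$, for any $\eta$ as in Theorem \ref{thm:known}(3).
\end{lemma}

\begin{proof}
The first map is the projection of an open subset of a product, so it is a microfibration. Its fibers are contractible, so it is a weak equivalence \cite[Lemma 2.2]{Weiss}. The second map is locally trivial, because isotopies of $\Delta$ extend to isotopies of $M$ preserving $A$. The last claim is Theorem \ref{thm:known}(3), restricted to a union of components.
\end{proof}

\subsection{Parallel copies}

The next statement replaces the genericity of convex surfaces, which fails in families.

\begin{prop}
\label{prop:colors}
Let $A_0,\ldots,A_q$ be disjoint admissible surfaces, and put $U=\bigcup_c U(A_c)$. Then the pair $(\cC_0,U)$ is $q$-connected.

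Suppose that $A_c=\pi^{-1}(a_c)$, where $a_c\subset\Sigma^\circ$ is transverse to $K(\zeta)$ near $\partial\Sigma$. Let $V(a_c)\subset\cI_0$ be the open set on which $a_c$ is transverse to $K(\xi)$, and put $V=\bigcup_c V(a_c)$. Then $(\cI_0,V)$ is $q$-connected as well.
\end{prop}

\begin{proof}
Let $\xi_t$, $t\in D^k$, be a family in $\cC_0$ with $k\le q$ and $\xi_t\in U$ for $t\in\partial D^k$. Choose disjoint neighborhoods $W_c$ of the $A_c$. Call a vector field \emph{$c$-good at $t$} if it is supported in $W_c$, vanishes near $\partial M$, and its time-one flow pulls $\xi_t$ back to a member of $U(A_c)$.

By Theorem \ref{thm:known}(1), such a field exists for every $c$ and $t$, and remains $c$-good at nearby parameters. So there is an $\epsilon>0$ with two properties:
\begin{itemize}
\item[(a)] for every $c$ and every subset of $D^k$ of diameter less than $\epsilon$, a single field is $c$-good on the whole subset;
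\item[(b)] for every $t\in\partial D^k$ there is a $c$ such that $\xi_{t'}\in U(A_c)$ whenever $|t'-t|<\epsilon$.
\end{itemize}

Cover $D^k$ by finitely many closed sets $Q$, each with a color $c(Q)\in\{0,\ldots,q\}$ and a neighborhood $Q'$ of diameter less than $\epsilon$, so that neighborhoods of the same color are disjoint. For instance, take a fine triangulation. Use the closed stars of the barycenters of its simplices in the second barycentric subdivision, colored by the dimension of the simplex.

Choose a field $v_Q$ that is $c(Q)$-good on $Q'$, and take $v_Q=0$ whenever that choice is good. Choose $\rho_Q:D^k\to[0,1]$ supported in $Q'$ and equal to $1$ on $Q$. Put
$$v_t=\sum_Q\rho_Q(t)\,v_Q,$$
and let $\xi_{t,s}$ be the pullback of $\xi_t$ by the time-$s$ flow of $v_t$.

For each $t$, at most one term of the sum is non-zero on any given $W_c$. Hence $\xi_{t,1}\in U(A_{c(Q)})$ for $t\in Q$. If $t\in\partial D^k$, take $c$ as in (b). Any $Q'$ of color $c$ containing $t$ has $v_Q=0$, so $\xi_{t,s}\in U(A_c)$ for all $s$. This proves the first claim.

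For the second, use invariant lifts of vector fields on $\Sigma$, and ordinary transversality in place of Theorem \ref{thm:known}(1).
\end{proof}

We combine this with the Mayer--Vietoris principle for weak equivalences \cite{May}. It concerns a map between spaces with open covers indexed by the same finite set, which sends each member of the first cover into the corresponding member of the second. If the map is a weak equivalence on every intersection of one or more members, then it is a weak equivalence.

\section{Sutured Disks and Tight Solid Tori}
\label{sec:disks}

This is the one case in which we cut along horizontal surfaces.

\begin{prop}
\label{prop:solid}
If $\Sigma$ is a disk with at most one cone point, then $\cI\to\cC$ is a weak equivalence.
\end{prop}

\begin{proof}
Write $M$ as the quotient of $D^2\times\R$ by $(z,t)\mapsto(\rho z,t+1)$, where $\rho$ is a rotation of order $p\ge1$ and the circle acts by translation in $t$. Let $D_t$ be the image of $D^2\times\{t\}$. By Lemma \ref{lem:germ}, we may choose $\zeta$ so that these disks are admissible. For an invariant structure $\xi_K$ with dividing set $K$, they are convex, and are divided by the preimage $\widetilde K\subset D^2$ of $K$.

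We first determine the components of $\cC$. Take $\xi\in\cC$, and lift it to a tight structure $\hat\xi$ on the $p$-fold cover $\widehat M=D^2\times\R/p\Z$. Suppose that $D$ is a convex disk in $\widehat M$, isotopic relative to its boundary to a horizontal disk, with dividing set $\Delta$. Then $\Delta$ is a chord diagram. By Theorem \ref{thm:known}(3), after an isotopy $\hat\xi$ agrees near $D$ with the invariant structure on $\widehat M$ whose dividing set is $\Delta$. The rest of $\widehat M$ is a ball, so by (4) the two structures are isotopic. By (5), the isotopy class of $\Delta$ therefore depends only on the component of $\xi$. In particular it is independent of $D$ and of its height.

The deck transformation preserves $\hat\xi$, and takes $D$ to a disk with dividing set $\rho\Delta$. So the signed chord diagram $\Delta$ is invariant under $\rho$. If $p>1$, then $\rho$ acts on the dual tree of $\Delta$ without inverting an edge, and fixes exactly one region. It follows that $\Delta$ is isotopic to $\widetilde K$ for a dividing set $K$ on $\Sigma$ without closed curves, unique up to isotopy. Repeating the argument with the ball, now in $M$, shows that $\xi$ is isotopic to $\xi_K$. Thus $\pi_0\cI\to\pi_0\cC$ is a bijection.

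The components of $\cI$ are weakly contractible, so it remains to show the same for the component $\cC_0$ of $\xi_K$. Fix $q$, and choose disjoint horizontal disks $A_0,\ldots,A_q$. Let $A$ be the union of one or more of them.

By what we just proved, the image of $\widetilde U(A)\to\cM(A)$ is the single component in which every disk carries the diagram $\widetilde K$. This component is weakly contractible. By Lemma \ref{lem:bundle}, the fiber is weakly equivalent to $\cC_0(\eta)$, where $\eta$ is the germ of $\xi_K$ along $\partial M\cup A$. The complement of $\partial M\cup A$ is a union of balls. Rounding their corners inside the region where a given compact family agrees with $\eta$, we see from Theorem \ref{thm:known}(4) that $\cC_0(\eta)$ is weakly contractible.

So every intersection of the sets $U(A_c)$ is weakly contractible, and hence so is their union. By Proposition \ref{prop:colors}, $\pi_k\cC_0=0$ for $k\le q$. Since $q$ was arbitrary, we are done.
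\end{proof}

\section{Equivalence of the Invariant and General Theories}
\label{sec:equiv}

\subsection{Comparison along vertical surfaces}

A \emph{cutting system} is a non-empty finite union $a\subset\Sigma^\circ$ of disjoint simple closed curves and properly embedded arcs, subject to the following requirements.
\begin{itemize}
\item No closed component bounds a disk with at most one cone point.
\item The arcs end at sutures, where they are transverse to $K(\zeta)$. The fibers over their ends are closed leaves of the characteristic foliation of $\pi^{-1}(a)$, without singular points.
\item Each arc of $\partial\Sigma\setminus a$ contains a suture in its interior.
\end{itemize}
The requirement on the fibers only excludes one tangent direction at each end of an arc. Those fibers are non-degenerate closed leaves, because $u$ has a simple zero there. So $A=\pi^{-1}(a)$ is admissible.

Let $V(a)\subset\cI_0$ be the set on which $K(\xi)$ is transverse to $a$.

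\begin{lemma}
\label{lem:compare}
Let $a$ be a cutting system and $A=\pi^{-1}(a)$. Suppose that:
\begin{enumerate}
\item for every $\xi\in U(A)$, the dividing curves on $A$ are isotopic in $A$ to fibers;
\item for every $\xi\in\cI_0$, the set $K(\xi)$ meets every component of $a$;
\item for every component of $\Sigma$ cut along $a$, and every boundary condition on the Seifert manifold over it, $\cI\to\cC$ is a weak equivalence.
\end{enumerate}
Then $V(a)\subset U(A)$, and this inclusion is a weak equivalence.
\end{lemma}

\begin{proof}
The inclusion follows from (2) and Lemma \ref{lem:interlace}.

Let $\cM(a)$ be the space of finite subsets $\delta$ of the interior of $a$ that meet every component of $a$, with alternating signs on $a\setminus\delta$. At the ends of the arcs, we require the signs prescribed by $\zeta$. Let $\cM^v(A)\subset\cM(A)$ be the union of the components that contain some $\pi^{-1}(\delta)$. The map $\cM(a)\to\cM^v(A)$ is a weak equivalence. Indeed, on both sides the components are indexed by the number of dividing curves. For an annulus they are weakly contractible. For a torus they are weakly equivalent to the circle of equally spaced vertical multicurves \cite{Gramain}.

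The dividing set of a convex torus, or of a convex annulus with Legendrian boundary, is non-empty. So by (1), $\widetilde U(A)$ lies over $\cM^v(A)$. Let $\widetilde V(a)$ be the space of pairs $(\xi,\delta)$, where $\xi\in V(a)$ and $\delta$ interlaces $a\cap K(\xi)$ as in Lemma \ref{lem:interlace}. The choices of $\delta$ form a product of intervals, so $\widetilde V(a)\to V(a)$ is a weak equivalence. We have a commutative square
$$\begin{CD}
\widetilde V(a) @>>> \widetilde U(A)\\
@VVV @VVV\\
\cM(a) @>{\simeq}>> \cM^v(A).
\end{CD}$$
The right-hand map is a fibration by Lemma \ref{lem:bundle}. The left-hand map is one because isotopies of $\delta$ extend to equivariant isotopies of $M$. It is therefore enough to compare fibers.

Fix $\delta$. Choose an invariant germ $\eta$ along $\partial M\cup A$ that extends $\zeta$, such that $K(\eta)$ is transverse to $a$ and interlaces $\delta$ with the given signs. By Lemma \ref{lem:bundle}, the right-hand fiber is weakly equivalent to $\cC_0(\eta)$.

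The left-hand fiber is weakly equivalent to $\cI_0(\eta)$. To see this, apply Lemma \ref{lem:lutz} to both spaces, with $Z=\partial\Sigma$ and $Z=\partial\Sigma\cup a$ respectively. This turns them into spaces of dividing sets. The first consists of dividing sets meeting each interval of $a\setminus\delta$ once, transversally and with a given sign. In the second, the germs at these intersections are fixed as well. Those germs range over a contractible space.

It remains to compare $\cI_0(\eta)$ with $\cC_0(\eta)$. Take a family
$$(D^k,\partial D^k)\to(\cC_0(\eta),\cI_0(\eta)).$$
All its members agree with $\eta$ on a neighborhood of $\partial M\cup A$. Remove a smaller invariant neighborhood, choosing the boundary of its image in $\Sigma$ smooth and transverse to $K(\eta)$. Each new boundary circle meets $K(\eta)$: it either runs along a closed component of $a$, or runs past a suture not on $a$.

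What remains is a union of Seifert manifolds as in (3), with boundary conditions. They are $\pi_1$-injective in $M$, so the restricted structures are universally tight. By (3), we can deform the family on these pieces to an invariant one, relative to $\partial D^k$ and to their boundaries. Extended by $\eta$, the deformation stays in $\cC_0(\eta)$, since $\cC_0$ is a union of components. Hence $\cI_0(\eta)\to\cC_0(\eta)$ is a weak equivalence.
\end{proof}

\begin{corollary}
\label{cor:range}
Let $a_0,\ldots,a_q$ be disjoint arcs or closed curves. Suppose that every union of one or more of them is a cutting system satisfying the hypotheses of Lemma \ref{lem:compare}. Then $\cI_0\to\cC_0$ induces a bijection on $\pi_j$ for $j<q$, at all basepoints.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:compare} and the Mayer--Vietoris principle,
$$\bigcup_c V(a_c)\longrightarrow\bigcup_c U(\pi^{-1}(a_c))$$
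is a weak equivalence. By Proposition \ref{prop:colors}, these two spaces include into $\cI_0$ and $\cC_0$ by $q$-connected maps.
\end{proof}

\subsection{Manifolds with boundary}

\begin{theorem}
\label{thm:bounded}
Let $\Sigma$ have non-empty boundary, and let $\zeta$ be a boundary condition. Then both maps in
$$\cD\longleftarrow\cI(M,\zeta)\longrightarrow\cC(M,\zeta)$$
are weak homotopy equivalences. In particular, every component of $\cC(M,\zeta)$ is weakly contractible. If $\Sigma$ has no cone points, then $\cC(M,\zeta)$ is the space of all tight contact structures extending $\zeta$.
\end{theorem}

\begin{proof}
The left-hand map was treated in Section \ref{sec:not}, and the last sentence follows from Theorem \ref{thm:known}(5). For the right-hand map we use induction on $-\chi(\Sigma^\circ)$. Disks with at most one cone point are covered by Proposition \ref{prop:solid}.

Any other $\Sigma$ contains a properly embedded arc that is not boundary-parallel in $\Sigma^\circ$. Cut along one or more parallel copies of this arc. Every resulting component, with its cone points removed, has Euler characteristic greater than $\chi(\Sigma^\circ)$. So the theorem holds for all of them.

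Take a family $(D^k,\partial D^k)\to(\cC,\cI)$, and put $q=k+1$. The members of the family agree with $\zeta$ on a common collar. Inside this collar, replace each circle of $\partial\Sigma$ by one that zigzags across an arc of $K(\zeta)$, so that it carries at least $4(q+1)$ sutures. It is enough to deform the family to an invariant one on the resulting smaller manifold. We may therefore assume that every boundary circle has this many sutures.

Now choose disjoint parallel copies $a_0,\ldots,a_q$ of the arc. Place their ends at sutures, leaving at least one unused suture between consecutive ends, and choose their directions at the ends generically. Every union of these arcs is then a cutting system.

We check the hypotheses of Lemma \ref{lem:compare}, with $\cC_0=\cC$. The boundary of $\pi^{-1}(a_c)$ has twisting zero relative to this annulus. So when the annulus is convex, its dividing set misses the boundary. By tightness, no dividing curve is contractible. Every dividing curve is therefore isotopic to a fiber, which is (1). Hypothesis (2) holds because the arcs end on $K(\zeta)$, and (3) holds by induction.

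By Corollary \ref{cor:range}, $\cI\to\cC$ is bijective on $\pi_j$ for $j\le k$. So our family can be deformed into $\cI$ relative to $\partial D^k$.
\end{proof}

\subsection{Closed manifolds}

Now let $\Sigma$ be closed and hyperbolic. A convex torus has no boundary to hold its dividing curves vertical, so we must choose the torus with care.

\begin{lemma}
\label{lem:vertical}
Let $\xi$ be invariant, with non-empty essential dividing set $K$. There is an essential simple closed curve $a\subset\Sigma^\circ$ such that every convex torus isotopic to $\pi^{-1}(a)$ has dividing curves in the class of the fiber.
\end{lemma}

\begin{proof}
Let $\gamma$ be a component of $K$. It is essential and non-peripheral in $\Sigma^\circ$. So there is an essential simple closed curve $a$ that cannot be isotoped off $\gamma$ in $\Sigma^\circ$. Put the two curves in minimal position.

Any lift of $a$ to $\widetilde\Sigma$ meets any lift of $\gamma$ at most once. Otherwise there would be an innermost bigon. Its stabilizer is trivial, since a non-trivial rotation of the bigon would exchange a lift of $a$ with a lift of $\gamma$. It would therefore project to a bigon in $\Sigma^\circ$, contradicting minimality.

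Consequently, in the annular cover $\Sigma_a$ of $\Sigma$ associated to $a$, some component of the preimage of $K$ runs from one end to the other. No component of this preimage is closed. A contractible one is excluded because $K$ is essential, and a non-contractible one would cross the component just found.

Let $T$ be a convex torus isotopic to $\pi^{-1}(a)$. It lifts to the cover $S^1\times\Sigma_a$ of $M$. The lift lies over a compact annulus $N\subset\Sigma_a$, whose boundary we take transverse to the dividing set. The dividing set in $N$ consists of spanning arcs, of which there is at least one, and boundary-parallel arcs.

Suppose that there is a boundary-parallel arc, and take an outermost one. Attach a collar to $N$ in which one end of this arc is joined to the adjacent endpoint of a different arc, while all other endpoints continue straight across. This creates no closed curve, keeps the spanning arcs, and reduces the number of endpoints. After finitely many steps, only spanning arcs remain.

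By Lemma \ref{lem:lutz}, the contact structure on $S^1\times N$ therefore embeds in an $\R$-invariant neighborhood of a convex torus with vertical dividing curves. After a small isotopy, $T$ contains a Legendrian curve of twisting zero parallel to its own dividing curves. By Theorem \ref{thm:known}(6), this curve is vertical.
\end{proof}

\begin{theorem}
\label{thm:closed}
Let $\Sigma$ be closed and hyperbolic, and let $\xi$ be an invariant contact structure with non-empty essential dividing set. The component $\cC_0$ of $\xi$ in the space of all contact structures on $M$ is weakly contractible. The invariant structures in $\cC_0$ are exactly those whose dividing set is isotopic to $K(\xi)$, with signs.
\end{theorem}

\begin{proof}
Take $a$ from Lemma \ref{lem:vertical}. By Gray's theorem, the conclusion of that lemma holds for every member of $\cC_0$. Let $a_0,\ldots,a_q$ be disjoint parallel copies of $a$. Any union of them satisfies hypothesis (1) of Lemma \ref{lem:compare}, and it satisfies (3) by Theorem \ref{thm:bounded}.

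For (2), suppose that $\xi'\in\cI_0$ and that $K(\xi')$ misses $a_c$. The characteristic foliation of $\pi^{-1}(a_c)$ is then invariant and transverse to the fibers. So it is linear, with a slope that is not vertical. A small perturbation gives a convex torus with non-vertical dividing curves, which is impossible.

Corollary \ref{cor:range} now applies for every $q$, so $\cI_0\to\cC_0$ is a weak equivalence. In particular $\cI_0$ is connected, and we have just seen that its members have non-empty dividing sets. By Lemma \ref{lem:lutz}, $\cI_0$ is the preimage of one component of $\cD$, and is weakly equivalent to it.
\end{proof}

\section{Contactomorphisms and Legendrian Fibers}
\label{sec:app}

Throughout this section, $(M,\xi)$ is as in Theorem \ref{thm:closed}, and $K=K(\xi)$. We write $\Diff(M)$ for the group of orientation-preserving diffeomorphisms.

\subsection{The contactomorphism group}

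The manifold $M$ is Haken, because it contains an essential vertical torus. By Waldhausen \cite{Waldhausen}, every mapping class contains a diffeomorphism $\phi$ with $\phi_*X=\pm X$. Let $\bar\phi$ be the induced map of $\Sigma$. We say that the class \emph{preserves $K$} if $\bar\phi(K)$ is isotopic to $K$, with the signs of the regions kept when $\phi_*X=X$ and exchanged when $\phi_*X=-X$.

By Hatcher \cite{Hatcher,Smale} and Ivanov \cite{Ivanov}, the circle action includes into the identity component of $\Diff(M)$ by a weak equivalence.

\begin{corollary}
\label{cor:cont}
The inclusion $\Cont(M,\xi)\to\Diff(M)$ is a weak equivalence onto the union of the components that preserve $K$. In particular, it is injective on $\pi_0$, and the circle action includes into the identity component of $\Cont(M,\xi)$ by a weak equivalence.
\end{corollary}

\begin{proof}
By Gray's theorem, $\phi\mapsto\phi_*\xi$ is a fibration from $\Diff(M)$ to the space of contact structures, with fiber $\Cont(M,\xi)$; see \cite{GM}. The component $\cC_0$ is weakly contractible, so the fiber includes by a weak equivalence into the preimage of $\cC_0$.

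If $\phi_*X=\pm X$, then $\phi_*\xi$ is invariant, and its dividing set is $\bar\phi(K)$ with the signs described above. By Theorem \ref{thm:closed}, it lies in $\cC_0$ exactly when $\phi$ preserves $K$.
\end{proof}

For a circle bundle, the known description of $\pi_0\Diff(M)$ turns this into an exact sequence
$$1\to H^1(\Sigma;\Z)\to\pi_0\Cont(M,\xi)\to G_K\to1.$$
Here $G_K$ consists of the mapping classes of $\Sigma$ that preserve $K$ up to isotopy, and that either preserve both the orientation and the signs or reverse both.

The same fibration applies in the setting of Theorem \ref{thm:bounded}, where the components of $\Diff(M,\partial M)$ are weakly contractible \cite{Hatcher,Ivanov}. It shows that the contactomorphisms fixed near $\partial M$ also have weakly contractible components, which inject into $\pi_0\Diff(M,\partial M)$.

\subsection{Legendrian fibers}

Suppose now that $M$ is a circle bundle. Let $\mathcal L$ be the space of oriented Legendrian knots that are isotopic to a fiber, by an isotopy taking the contact framing to the framing given by the fibration. The fiber over each point of $K$ belongs to $\mathcal L$.

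\begin{theorem}
\label{thm:leg}
The map $K\to\mathcal L$ is a weak homotopy equivalence.
\end{theorem}

\begin{proof}
Let $N=S^1\times D^2$, with the invariant contact structure $\xi_N=\ker(dx+y\,d\theta)$. The maps $(\theta,x,y)\mapsto(\theta,sx,sy)$, $0<s\le1$, are equivariant contact embeddings. By this scaling and the standard neighborhood theorem, the space of contact embeddings of $N$ is weakly equivalent to the space of Legendrian embeddings of its core. In the same way, the equivariant contact embeddings of $N$ in $(M,\xi)$ form a space weakly equivalent to $\pi^{-1}(K)$, the space of Legendrian fibers parametrized by the action.

Let $\cE^{eq}$ be the connected space of orientation-preserving equivariant embeddings of $N$ in $M$. Let $\cE$ be the component containing it in the space of all embeddings. We claim that $\cE^{eq}\to\cE$ is a weak equivalence. Let $M'$ be the exterior of a fiber. By \cite{Waldhausen,Hatcher,Ivanov}, equivariant diffeomorphisms include by a weak equivalence into $\Diff(M',\partial M')$, and into the union of those components of $\Diff(M)$ that preserve the orientation of the fibers. The claim follows from the fibrations given by restricting diffeomorphisms to $N$.

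Let $P$ be the space of pairs $(\xi',e)\in\cC_0\times\cE$ with $e^*\xi'=\xi_N$. Let $P^{eq}\subset P$ be the subspace where $\xi'$ is invariant and $e$ is equivariant. By isotopy extension, these spaces fiber over $\cE$ and $\cE^{eq}$. The fiber of $P$ is a union of components of the space of tight structures on $M'$ with a fixed boundary condition. The fiber of $P^{eq}$ is its invariant part. By Theorem \ref{thm:bounded}, $P^{eq}\to P$ is therefore a weak equivalence.

By Gray's theorem and its equivariant version, $P$ and $P^{eq}$ also fiber over $\cC_0$ and $\cI_0$. Both of these bases are weakly contractible. So the fibers over $\xi$ are weakly equivalent. By the first paragraph, this says that $\pi^{-1}(K)$ includes by a weak equivalence into the space of parametrized members of $\mathcal L$. Dividing by reparametrizations gives the theorem.
\end{proof}

\end{document}
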